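\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathbb G}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\ve}{\varepsilon}

\title[Tagged particles and a slow barrier]{Tagged particles in long-range symmetric exclusion\\ with a slow barrier, out of equilibrium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the scaling limit of tagged particles in the symmetric exclusion process on $\Z$ when the jump law has finite variance and lets particles overtake each other. Jumps across the origin are slowed by a factor $\alpha n^{-\beta}$. The system is out of equilibrium and may start from a deterministic configuration. Any finite number of prescribed particles converge to independent time-inhomogeneous diffusions driven by the hydrodynamic density. These diffusions do not feel the barrier for $\beta<1$ and are reflected for $\beta>1$. For $\beta=1$ they snap across it, with permeabilities that depend on the density on both sides. The proof follows the rank of a particle instead of its position.
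\end{abstract}
\maketitle

\section{Introduction}

A conservative particle system can be observed in two ways. One can forget the identity of the particles and study their density, which leads to hydrodynamic limits and their fluctuations. Or one can paint a single particle and follow it, which is the problem of deriving Brownian motion from an interacting dynamics. Away from equilibrium much less is known about the second question. The usual methods control averages over many sites, whereas the motion of one particle is decided by the few sites around it.

We study this question for the exclusion process on $\Z$ with a symmetric jump law $p$ of finite variance $\sigma^2$. The main examples are the laws of finite range and the long-range law $p(z)=c_\gamma|z|^{-\gamma-1}$ with $\gamma>2$. The rates of all jumps between the negative and the non-negative sites are multiplied by $\alpha n^{-\beta}$. Cardoso, Gon\c calves and Jim\'enez-Oviedo proved in \cite{CGJ1} that the density $\rho$ solves the heat equation with diffusivity $\kappa=\sigma^2/2$. There is no condition at the origin if $\beta<1$, a Robin condition if $\beta=1$, and a Neumann condition if $\beta>1$. In \cite{CGJ2} they obtained the equilibrium fluctuations of the density and asked for the behaviour of a tagged particle. With nearest-neighbour jumps the order of the particles is preserved, and the answer can be read from the density fluctuations \cite{FGN}. As they point out, this fails once particles can overtake.

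Out of equilibrium the problem was open even without a barrier. In equilibrium, Kipnis and Varadhan \cite{KV} proved convergence to Brownian motion, except in the one-dimensional nearest-neighbour case, which is subdiffusive \cite{Arr}; see \cite{Set} for a recent account. Building on the work of Quastel \cite{Qua}, Rezakhanlou \cite{Rez} found the non-equilibrium limit of a particle \emph{chosen at random}, for finite range. For a \emph{prescribed} particle, non-equilibrium limits were known for nearest-neighbour exclusion \cite{JL}, for zero-range processes \cite{JLS}, for exclusion with stable jumps \cite{Jar}, and for Brownian motions with a local interaction \cite{Gri}. Diffusive exclusion with overtaking differs from these because the drift of the particle is of non-gradient type. The finite-range case is posed as an open problem in \cite{Jar}.

We solve this problem in dimension one, for finite or infinite range and for every strength of the barrier. Let $D(\cdot)$ be the equilibrium self-diffusion coefficient, let $m=\sum_{z\ge1}zp(z)$, and let $\rho_\pm$ be the values of $\rho$ at $0^\pm$. The limit of a prescribed particle is the diffusion with formal generator
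\begin{equation}\label{gen}
\partial_u\big(D(\rho)\,\partial_uF\big)+\big(D(\rho)-\kappa\big)\frac{\partial_u\rho}{\rho}\,\partial_uF .
\end{equation}
Its behaviour at the origin is as follows.
\begin{itemize}
\item For $0\le\beta<1$ there is no boundary condition.
\item For $\beta=1$ the two half-lines are joined by
\begin{equation}\label{bc}
D(\rho_\pm)\,\partial_uF(0^\pm)=\alpha m\,(1-\rho_\mp)\,\big[F(0^+)-F(0^-)\big].
\end{equation}
\item For $\beta>1$ the diffusion is reflected.
\end{itemize}
Thus at $\beta=1$ the barrier, although symmetric, is in general easier to cross in one direction than in the other. In equilibrium \eqref{bc} defines the snapping out Brownian motion of Lejay \cite{Lej}, which was derived for a single random walk in \cite{EFS}. We also show that distinct particles become independent, even if they start at adjacent sites. This gives a law of large numbers for the empirical measure of the trajectories.

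The proof does not use the non-gradient method. We number the particles from left to right, so that the dynamics acts on the ranks by random permutations, and we study the conditional law $h$ of the rank of the tagged particle given the unlabelled configuration. There are two main steps. First, the $L^2$ norm of $h$ decreases, and its dissipation controls the gradient of $h$, with no information on the density of the law of the configuration. Second, a summation by parts writes the flux of $h$ during a long microscopic time as this gradient times a function of the configuration. That function obeys a law of large numbers, which follows from the equilibrium theorem of \cite{KV}.

Several ideas are borrowed. The passage from dissipation to decay is Nash's \cite{Nash}; it was applied to a tagged particle in equilibrium in \cite{GGM}. The use of time to get around degenerate conductances is in the spirit of \cite{MO}. The rank is the microscopic form of the classical Lagrangian mass coordinate.

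We do not treat jump laws of infinite variance, and in particular not the borderline exponent $\gamma=2$ of \cite{CGJ2}. We assume that the initial configuration has both particles and holes on a mesoscopic scale, which excludes profiles that touch $0$ or $1$. These cases are left open here.

Section \ref{sec:res} states the results. Section \ref{sec:tight} proves tightness and Section \ref{sec:char} identifies the limit of one particle. Both rest on $L^2$ estimates that are proved in Section \ref{sec:L2}. Section \ref{sec:ind} treats several particles, and Appendix \ref{sec:aux} contains the auxiliary results.

\section{Statement of results}\label{sec:res}

\subsection{The model}

Let $p$ be a symmetric probability on $\Z$ with
\[
p(0)=0,\qquad p(1)>0,\qquad p(z_0)>0\ \text{ for some } z_0\ge2,\qquad 2\kappa:=\sum_z z^2p(z)<\infty .
\]
Fix $\alpha>0$, $\beta\ge0$ and $T>0$, and put $\alpha_n=\alpha n^{-\beta}$. The two \emph{sides} of the barrier are $\{x<0\}$ and $\{x\ge0\}$. A bond $\{x,y\}$ is \emph{slow} if its ends lie on different sides. We set $c_{x,y}=\alpha_np(y-x)$ on slow bonds and $c_{x,y}=p(y-x)$ on the others. The slow bonds have total rate $m\alpha_n$.

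Each bond carries an independent Poisson clock of rate $c_{x,y}$. If it rings when exactly one of its ends is occupied, the particle jumps to the other end. Otherwise nothing happens. We write $\eta_t\in\{0,1\}^\Z$ for the configuration at time $t$. The case $\alpha=1$, $\beta=0$ is the process without barrier.

Given a time interval of length $s$, cut $\Z$ at every half-integer that is not straddled by a bond ringing in that interval. We call the pieces \emph{islands}. For the translation invariant rates $(1\vee\alpha)p$ the cuts form an ergodic sequence of positive density, because $m<\infty$. By comparison, islands are finite, and for fixed $s$ the size of the island of a site is tight, uniformly in the site and in $n$. Different islands evolve separately, so the process and the trajectories of the particles are well defined.

\subsection{Notation}

We write $\tau$ for macroscopic times and $t,s$ for microscopic times. Let $\G=\R$ if $\beta<1$, and $\G=(-\infty,0^-]\cup[0^+,\infty)$ if $\beta\ge1$; the site $0$ is identified with $0^+$. Let $\theta=\alpha m$ if $\beta=1$ and $\theta=0$ otherwise. Given a measurable $\rho_0:\R\to[0,1]$, let $\rho$ be the bounded solution of
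\begin{equation}\label{heat}
\partial_\tau\rho=\kappa\,\partial_u^2\rho\ \text{ on }\G,\qquad \rho(0,\cdot)=\rho_0,\qquad
\kappa\,\partial_u\rho(\tau,0^\pm)=\theta(\rho_+-\rho_-)\ \text{ if }\beta\ge1 .
\end{equation}
It is smooth on $(0,\infty)\times\G$. We put $\lambda_\pm=\rho_\pm(1-\rho_\mp)$.

A finite set is \emph{$\delta$-balanced} if the fraction of its sites that are occupied lies in $[\delta,1-\delta]$. We make two assumptions on the initial laws $\mu_n$.
\begin{itemize}
\item[(H1)] For each $G\in C_c(\R)$, $n^{-1}\sum_xG(x/n)\eta(x)\to\int G\rho_0$ in $\mu_n$-probability.
\item[(H2)] There are $\delta>0$ and $\ell_n=o(\sqrt n)$ such that, with $\mu_n$-probability tending to one, every interval of $\ell_n$ sites in $[-n^9,n^9]$ is $\delta$-balanced.
\end{itemize}
They imply $\delta\le\rho\le1-\delta$. They hold for product measures with a continuous profile bounded away from $0$ and $1$, also after conditioning on finitely many sites. They allow $\mu_n$ to be a Dirac mass.

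Let $\nu^*_\varrho$ be the Bernoulli measure of density $\varrho\in(0,1)$ conditioned to have a particle at the origin, and let $X_t$ be the position of that particle in the process without barrier. We use the theorem of \cite{KV} in the following form (see also \cite{DFGW}): \emph{the conditional law of $X_t/\sqrt t$ given $\eta_0$ converges, in $\nu^*_\varrho$-probability, to a centred Gaussian law.} Its variance is denoted by $2D(\varrho)$. We check in the appendix that $D$ is measurable, and bounded away from $0$ and $\infty$ on compact subsets of $(0,1)$.

The \emph{mass coordinate} $y=H_\tau(u)$ and the diffusivity in this coordinate are
\[
H_\tau(u)=b(\tau)+\int_0^u\rho(\tau,u')\,du',\qquad b(\tau)=\kappa\int_0^\tau\partial_u\rho(\tau',0)\,d\tau',\qquad
a(\tau,y)=\big(\rho^2D(\rho)\big)\big(\tau,H_\tau^{-1}(y)\big).
\]
Note that $\partial_\tau H=\kappa\,\partial_u\rho$, and that the barrier sits at $y=b(\tau)$.

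\subsection{Main result}

We define the limit through its forward equation, which requires no regularity of $D$. A \emph{test function} on $(\tau_*,T)$ is a function $\phi$ equal to $\phi_\pm$ for $\pm(y-b(\tau))>0$, where $\phi_\pm\in C_c^\infty((\tau_*,T)\times\R)$, and $\phi_+=\phi_-$ if $\beta<1$. We put $[\phi]=(\phi_+-\phi_-)(\tau,b(\tau))$.

\begin{definition}\label{def:sol}
Let $0<\tau_*<T$. A \emph{solution on $[\tau_*,T]$} is a function $v\in C([\tau_*,T];L^2(\R))$ such that $\tilde v(\tau,y):=v(\tau,b(\tau)+y)$ belongs to $L^2(\tau_*,T;\mathcal H^1(\G))$ and, for all test functions,
\begin{equation}\label{weak}
\int_{\tau_*}^T\Big\{\int_\R\big(v\,\partial_\tau\phi-a\,\partial_yv\,\partial_y\phi\big)\,dy+\theta\,[\phi]\,(\lambda_-v_--\lambda_+v_+)\Big\}\,d\tau=0 .
\end{equation}
Here $\mathcal H^1$ is the Sobolev space, $v_\pm=\tilde v(\tau,0^\pm)$, and derivatives are taken off the curve $y=b(\tau)$.

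A \emph{fundamental solution from $u_0\in\G$} is a family of probability densities $v_\tau$, $0<\tau\le T$, that is a solution on every $[\tau_*,T]$ and such that the image of $v_\tau\,dy$ under $H_\tau^{-1}$ converges weakly in $\G$ to $\delta_{u_0}$ as $\tau\to0$.
\end{definition}

With $w(\tau,u)=v(\tau,H_\tau(u))$, equation \eqref{weak} is the weak form of
\[
\partial_\tau(\rho w)=\partial_u\big(\rho D(\rho)\,\partial_uw+\kappa\,w\,\partial_u\rho\big),
\]
with flux $\theta(\lambda_-w(0^-)-\lambda_+w(0^+))$ through the barrier when $\beta\ge1$. This is the forward equation of \eqref{gen} and \eqref{bc} for the density $\rho w$. The next result is proved in the appendix.

\begin{prop}\label{prop:uniq}
A solution on $[\tau_*,T]$ is determined by $v_{\tau_*}$. There is at most one fundamental solution from each $u_0\in\G$.
\end{prop}

\begin{definition}\label{def:Z}
A continuous real process $Z$ is the \emph{tagged diffusion from $u_0$} if $Y_\tau=H_\tau(Z_\tau)$ has the following properties.
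\begin{enumerate}
\item The laws of $Y_\tau$ have densities that form a fundamental solution from $u_0$.
\item For $0<\tau_1<\dots<\tau_l=\tau_*<T$ and continuous $F_i:\R\to[0,1]$, the measures $E[\prod_iF_i(Y_{\tau_i});Y_\tau\in dy]$, $\tau\ge\tau_*$, have densities that form a solution on $[\tau_*,T]$.
\end{enumerate}
\end{definition}

By Proposition \ref{prop:uniq} and induction on $l$, these properties determine the law of $Z$. Its existence is part of our main result.

\begin{thm}\label{thm}
Let $\alpha>0$ and $\beta\ge0$, and assume \textup{(H1)} and \textup{(H2)}. Let $x^1_n,\dots,x^N_n$ be distinct sites, occupied $\mu_n$-almost surely, with $x^i_n/n\to u_i$ in $\G$. Let $X^i_t$ be the position of the particle that starts at $x^i_n$. Then
\[
\big(n^{-1}X^1_{\tau n^2},\dots,n^{-1}X^N_{\tau n^2}\big)_{0\le\tau\le T}\ \Longrightarrow\ (Z^1,\dots,Z^N)
\]
in the Skorohod topology, where the $Z^i$ are independent and $Z^i$ is the tagged diffusion from $u_i$.
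\end{thm}

If $\rho_0\equiv\varrho$, then $b=0$ and $H_\tau(u)=\varrho u$, and \eqref{weak} is the heat equation of the Dirichlet form $D(\varrho)\int_\G(F')^2+\theta(1-\varrho)[F]^2$. This answers the question of \cite{CGJ2} on the tagged particle for $\gamma>2$.

\begin{cor}
Under $\nu^*_\varrho$, the process $n^{-1}X_{\tau n^2}$ converges to a Brownian motion with generator $D(\varrho)\partial_u^2$. It is free if $\beta<1$ and reflected at $0^+$ if $\beta>1$. If $\beta=1$ it is the snapping out Brownian motion with $D(\varrho)F'(0^\pm)=\alpha m(1-\varrho)[F(0^+)-F(0^-)]$.
\end{cor}

The last result contains the hydrodynamic limit of a family of painted particles. We write $X^{(x)}$ for the particle that starts at $x$, and $E_u$ for the expectation of the tagged diffusion from $u$.

\begin{cor}\label{cor:lln}
Assume \textup{(H1)} and \textup{(H2)}. For $G\in C_c(\R)$ and $F$ bounded and continuous on path space,
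\[
\frac1n\sum_{x:\,\eta_0(x)=1}G(\tfrac xn)\,F\big(n^{-1}X^{(x)}_{\cdot\,n^2}\big)\longrightarrow\int G(u)\,\rho_0(u)\,E_u[F(Z)]\,du\qquad\text{in probability.}
\]
\end{cor}

\section{Tightness}\label{sec:tight}

\subsection{Reductions and ranks}

Until Section \ref{sec:ind} we take $N=1$ and write $X$ and $u_0$ for $X^1$ and $u_1$. By passing to subsequences along which the assumptions hold almost surely and conditioning, we may take $\eta_0$ deterministic. Halving $\delta$ and enlarging $\ell_n$, we may assume that $\ell_n$ is a power of two and $\ell_n\ge n^{1/4}$.

For $k$ a power of two, a \emph{$k$-block} is a set $\{jk,\dots,(j+1)k-1\}$; it lies on one side. Let $\Lambda=[-2^{j_n},2^{j_n})\cap\Z$, where $n^8\le2^{j_n}<2n^8$. We switch off the bonds that are not contained in $\Lambda$. By Lemma \ref{lem:box} this does not affect the limit. A configuration on $\Lambda$ is \emph{$\delta$-admissible} if all its $\ell_n$-blocks are $\delta$-balanced. Constants $C,c$ may depend on $p,\alpha,\beta,\delta,T$ and on fixed test functions, but not on the $\delta$-admissible initial configuration. Throughout, $n$ is large.

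We use Liggett's inequality \cite[Proposition VIII.1.7]{Lig}: from a deterministic configuration,
\begin{equation}\label{neg}
\E\prod_{x\in I}\eta_t(x)\le\prod_{x\in I}\E\,\eta_t(x)\quad\text{for finite }I,\qquad\text{and likewise for }1-\eta_t .
\end{equation}
In particular the occupation variables are negatively correlated. Expanding exponential moments shows that their sums satisfy Hoeffding's inequality.

Number the particles from left to right by consecutive integers, their \emph{ranks}, so that at time $0$ the last particle on the left side has rank $0$. The set of ranks does not change in time. Let $x_i$ be the position of the particle of rank $i$, let $B$ be the rank of the last particle on the left side, and let $R_t$ be the rank of the tagged particle. Let $nH^n_\tau(u)$ be the rank, at time $\tau n^2$, of the last particle to the left of $nu$. The next two lemmas are proved in the appendix.

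\begin{lem}\label{lem:hydro}
\textup{(i)} If $\tau>0$ and $x_n/n\to u$ in $\G$, then $\E\,\eta_{\tau n^2}(x_n)\to\rho(\tau,u)$. If moreover $u\ne0$, the law of $\eta_{\tau n^2}(x_n+\cdot)$ converges to the Bernoulli measure of density $\rho(\tau,u)$.

\textup{(ii)} $H^n\to H$ in probability, uniformly on compact subsets of $[0,T]\times\R$. In particular $B(\eta_{\tau n^2})/n\to b(\tau)$.
\end{lem}

For a time interval $[t,t+s]$, let $\pi(i)$ be the rank at time $t+s$ of the particle that has rank $i$ at time $t$. Extend the permutation $\pi$ to $\Z$ by the identity and put $\Delta_i=\pi(i)-i$. Define
\begin{equation}\label{defA}
A_j=\sum_{i\le j}\big(\pi(i)-j\big)_++\sum_{i>j}\big(j-\pi(i)\big)_+\ \le\ \sum_i\big(|\Delta_i|-|i-j|\big)_+,\qquad \bar A_j=\E[A_j\,|\,\eta_t].
\end{equation}

\begin{lem}\label{lem:disp}
The following bounds hold conditionally on $\eta_t$, uniformly in $\eta_t$, $i$, $j$ and $n$.

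\textup{(i)} The total variations on $[t,t+s]$ of the position and of the rank of a particle have mean at most $Cs$.

\textup{(ii)} For fixed $s$, $\E\Delta_i^2\le C_s$ and $\E(|\Delta_i|-k)_+\le\ve_s(k)$, where $\ve_s$ is non-increasing and summable. Hence $\PP(|\Delta_i|\ge n)=o(n^{-2})$, and the variables $A_j$ are uniformly integrable.
\end{lem}

\subsection{The conditional law of the rank}

Let $\Psi\in[0,1]$ be a function of the process up to a time $t_*$. The basic case is $\Psi=1$, $t_*=0$. For $t\ge t_*$ set
\[
h_t(i)=\E\big[\Psi\,\one\{R_t=i\}\,\big|\,\eta_t\big],\qquad \nabla_jh_t=h_t(j+1)-h_t(j),\qquad Q(t)=\E\sum_ih_t(i)^2 .
\]
Put $\omega_j=\alpha_n$ if $j=B$ and $\omega_j=1$ otherwise. Let $t_0=L_0\ell_n^2$, where $L_0\ge1$ is the constant of Lemma \ref{lem:smooth}, so that $\sqrt n\le t_0=o(n)$. The following estimates are proved in Section \ref{sec:L2}.

\begin{prop}\label{prop:key}
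There are a set $\mathcal R$ of configurations and weights $r_j(\eta)$, with $1\le r_j\le n^{o(1)}$ on $\mathcal R$, such that the following holds.

\textup{(i)} $\PP(\eta_t\notin\mathcal R)\le n^{-100}$ for $t_0\le t\le n^3$. Every $\eta\in\mathcal R$ is $\delta/4$-admissible and satisfies $\sum_{j\in J}r_j^2\le C|J|$ for each interval $J$ of at least $n^{1/8}$ ranks.

\textup{(ii)} Let $\mathfrak e_t=\one_{\mathcal R}(\eta_t)\sum_j\omega_jr_j^{-1}(\nabla_jh_t)^2$, the sum running over pairs $j,j+1$ of ranks, and let $\mathcal E(t)=\E\,\mathfrak e_t$. Then
\[
Q(t)+\int_t^\infty\mathcal E(t')\,dt'\le Ct^{-1/2}\qquad\text{for }t_*\vee2t_0\le t\le n^3 .
\]
\end{prop}

The event $\{\eta_t\notin\mathcal R\}$ contributes a negligible amount to every expectation in this section and the next, and we ignore it there. On $\mathcal R$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{osc}
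\sum_{j\in J\setminus\{B\}}|\nabla_jh_t|\le C\big(|J|\,\mathfrak e_t\big)^{1/2}\qquad\text{for intervals $J$ with }|J|\ge n^{1/8}.
\end{equation}
For $f:\Z\to[0,1]$ let $V(f)=\|f\|_\infty+\max_J\sum_{j\in J}|\nabla_jf|$, where $J$ runs over intervals of $n$ integers. Extend $h_t$ by zero. Each rank lies in an interval of $n$ ranks on its own side, and on such an interval the minimum of $h_t$ is at most $1/n$. Therefore \eqref{osc} gives
\begin{equation}\label{V}
V(h_t)\le C\big(n^{-1}+(n\mathfrak e_t)^{1/2}\big).
\end{equation}

\subsection{The flux of the rank}

\begin{lem}\label{lem:flux}
Fix $s>0$ and $\phi\in C_c^2(\R)$. For every configuration $\eta_t$ and every $f\ge0$ with $\sum_if(i)\le1$,
\[
\sum_if(i)\,\E\Big[\phi\big(\tfrac{\pi(i)}n\big)-\phi\big(\tfrac in\big)\,\Big|\,\eta_t\Big]
=-\frac1n\sum_j\nabla_jf\;\phi'(\tfrac jn)\,\bar A_j+o(n^{-1})V(f)+o(n^{-2}).
\]
The errors depend only on $s$, on $\|\phi\|_{C^2}$ and on the diameter of the support of $\phi$.
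\end{lem}

\begin{proof}
Let $J$ be the set of integers within distance $2n$ of the convex hull of $n\operatorname{supp}\phi$. By Lemma \ref{lem:disp}(ii), the terms with $i\notin J$ contribute $o(n^{-2})$. Let $\tilde f=f\one_J$ and $W_j=\sum_{i\le j}[\phi(\pi(i)/n)-\phi(i/n)]$. Summation by parts gives
\begin{equation}\label{sbp}
\sum_i\tilde f(i)\big[\phi(\tfrac{\pi(i)}n)-\phi(\tfrac in)\big]=-\sum_j\nabla_j\tilde f\;W_j,\qquad \sum_j|\nabla_j\tilde f|\le CV(f).
\end{equation}
The sets $\{i:i\le j<\pi(i)\}$ and $\{i:\pi(i)\le j<i\}$ have the same cardinality, so
\[
W_j=\sum_{i\le j<\pi(i)}\big[\phi(\tfrac{\pi(i)}n)-\phi(\tfrac jn)\big]+\sum_{\pi(i)\le j<i}\big[\phi(\tfrac jn)-\phi(\tfrac{\pi(i)}n)\big].
\]
It follows that $|W_j|\le CA_j/n$ and
\[
\big|nW_j-\phi'(\tfrac jn)A_j\big|\le C\sum_i\big(|\Delta_i|-|i-j|\big)_+\min\{1,|\Delta_i|/n\}.
\]
The right side has conditional mean at most $C\sum_i\min\{\ve_s(|i-j|),C_s/n\}$, which tends to zero.
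\end{proof}

\subsection{Tightness of the rank}

\begin{prop}\label{prop:short}
For $\ve>0$ and $\tau\le1$,
\[
\limsup_{n\to\infty}\ \sup\ \PP\big(|R_t-R_0|>\ve n\big)\le C_\ve\,\tau^{1/4},
\]
where the supremum is over $t\le\tau n^2$, all $\delta$-admissible initial configurations and all choices of the tagged particle. If $\beta\ge1$, the probability that the particle changes side before time $\tau n^2$ is at most $C\tau^{1/4}+o(1)$.
\end{prop}

\begin{proof}
Take $\Psi=1$. By Proposition \ref{prop:key}(ii), $\int_t^{2t}\mathcal E^{1/2}\le Ct^{1/4}$ for $2t_0\le t\le n^3$. Summing over dyadic intervals and using \eqref{V},
\begin{equation}\label{intV}
\frac1n\int_{2t_0}^{\tau n^2}\E\,V(h_t)\,dt\le C\tau^{1/4}.
\end{equation}
Let $\phi$ be a smooth function with values in $[0,1]$, equal to $1$ at $R_0/n$ and supported within distance $\ve$ of that point. Put $\varphi(t)=\E\,\phi(R_t/n)$. By Lemma \ref{lem:disp}(i), $\varphi$ varies by $o(1)$ on $[0,2t_0+1]$ and on any unit interval. By Lemma \ref{lem:flux} with $s=1$,
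\[
|\varphi(t+1)-\varphi(t)|\le C_\ve\, n^{-1}\,\E\,V(h_t)+o(n^{-2}).
\]
Integrating in $t$ and using \eqref{intV}, we get $1-\varphi(t)\le C_\ve\tau^{1/4}+o(1)$ for $t\le\tau n^2$. This is the first claim.

If $\beta\ge1$, a slow clock rings before time $2t_0$ with probability $o(1)$. At a later time $t$ the tagged particle changes side at mean rate at most $2m\alpha_n\E\|h_t\|_\infty$. The second claim now follows from \eqref{intV}.
\end{proof}

The total jump rate in $\Lambda$ is $O(n^8)$. Bounding the expected number of exits from $\mathcal R^c$ by Proposition \ref{prop:key}(i), we see that $\eta_t\in\mathcal R$ for all $t\in[t_0,Tn^2]$ with probability tending to one. We may therefore apply Proposition \ref{prop:short}, with $\delta/4$ in place of $\delta$, at any stopping time in $[t_0,Tn^2]$. Before time $t_0$ the rank varies by $o(n)$. Hence Aldous' criterion holds and $(R_{\tau n^2}/n)_{\tau\le T}$ is tight. Its limit points are continuous, because $n^2\sum_{|z|>\ve n}p(z)\to0$.

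\section{Characterization of limit points}\label{sec:char}

Fix a subsequence along which $R_{\tau n^2}/n$ converges to a process $Y$. The functions $H^n_\tau$ are monotone, $\partial_uH_\tau\ge\delta$, and $|H^n_\tau(X_{\tau n^2}/n)-R_{\tau n^2}/n|\le1/n$. By Lemma \ref{lem:hydro}(ii), $X_{\tau n^2}/n$ converges to $Z_\tau=H_\tau^{-1}(Y_\tau)$. We show that $Z$ satisfies Definition \ref{def:Z}.

Let $\Psi=\prod_iF_i(R_{\tau_in^2}/n)$ with $\tau_i\le\tau_*$ as in that definition; the case $\Psi=1$ is included. In this section $t=\tau n^2$, and integrals in $\tau$ are over $[\tau_*,T]$. Constants may depend on $\tau_*$. Proposition \ref{prop:key} and \eqref{V} give
\begin{equation}\label{apr}
nQ(t)\le C,\qquad \int n^3\mathcal E(t)\,d\tau\le C,\qquad \int\E\big[(nV(h_t))^2\big]\,d\tau\le C .
\end{equation}

\subsection{Regularity}\label{sec:reg}

Let $v^n(\tau,y)=n\,\E\,h_t(B+\lceil ny\rceil)$. By \eqref{apr} it is bounded in $L^2(dy)$. Since $B/n\to b(\tau)$, the measure $E[\prod_iF_i(Y_{\tau_i});Y_\tau\in dy]$ has a density $v_\tau\in L^2$, and $v^n(\tau,\cdot)$ converges weakly to $\tilde v(\tau,\cdot)=v_\tau(b(\tau)+\cdot)$.

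Away from $y=0$, the derivative $\partial_yv^n$ is the measure
\[
\gamma^n=d\tau\sum_{j\ne0}n\,\E[\nabla_{B+j}h_t]\,\delta_{j/n}(dy).
\]
Let $\psi$ have compact support and be continuous on each of the two closed half-planes. Then
\[
\Big(\int|\psi|\,d|\gamma^n|\Big)^2\le\int n^3\mathcal E(t)\,d\tau\,\cdot\int\frac1n\,\E\Big[\one_{\mathcal R}\sum_jr_{B+j}\,\psi(\tau,\tfrac jn)^2\Big]d\tau+o(1)\le C\|\psi\|_2^2+o(1).
\]
In the last step we grouped the ranks into intervals of length $\lceil n^{1/8}\rceil$. Thus $\partial_y\tilde v$ is square integrable on each half-plane, and
\begin{equation}\label{grad}
\int\psi\,d\gamma^n\longrightarrow\iint\psi\,\partial_y\tilde v\,dy\,d\tau .
\end{equation}
The same bound shows that $|\gamma^n|$ gives mass at most $C\sqrt\ve+o(1)$ to $\{|y|\le\ve\}$. Comparing $v^n(\tau,0^\pm)$ with the averages of $v^n$ over adjacent intervals of length $\ve$, we obtain
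\begin{equation}\label{trace}
n\,\E\,h_t(B)\to v_-(\tau),\qquad n\,\E\,h_t(B+1)\to v_+(\tau),
\end{equation}
when tested against bounded functions of $\tau$. If $\beta<1$, then
\begin{equation}\label{nojump}
\int n\,\E|\nabla_Bh_t|\,d\tau\le\Big(\frac{n^{o(1)}}{n\alpha_n}\int n^3\mathcal E(t)\,d\tau\Big)^{1/2}+o(1)\longrightarrow0,
\end{equation}
so $v_+=v_-$. In all cases $\tilde v\in L^2(\tau_*,T;\mathcal H^1(\G))$.

\subsection{The bulk term}

Fix a test function $\phi$ and a microscopic time $s\ge1$, which will tend to infinity after $n$. Let $\Phi_{t'}(\tau)=\phi_\pm(\tau,R_{t'}/n)$, the sign being the side of $X_{t'}$. We shift the variable $\tau$ by $s/n^2$ in the first term below, and use that $Y_\tau$ has no atom at $b(\tau)$. This gives
\begin{equation}\label{start}
\frac{n^2}s\int\E\big[\Psi\,\big(\Phi_{t+s}(\tau)-\Phi_t(\tau)\big)\big]\,d\tau\longrightarrow-\iint v\,\partial_\tau\phi\,dy\,d\tau .
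\end{equation}
Given $\eta_t$, the clocks after time $t$ are independent of $(\Psi,R_t)$. Write $\phi_{(i)}$ for $\phi_-(\tau,\cdot)$ if $i\le B(\eta_t)$, and for $\phi_+(\tau,\cdot)$ otherwise. The left side of \eqref{start} equals $\mathcal B_n+\mathcal C_n$, where
\[
\mathcal B_n=\frac{n^2}s\int\E\sum_ih_t(i)\big[\phi_{(i)}(\tfrac{\pi(i)}n)-\phi_{(i)}(\tfrac in)\big]\,d\tau
\]
and $\mathcal C_n$ is the correction due to the particles that end on the other side.

For the process on $\Z$ without barrier, started from a configuration $\eta$ with a particle of rank $0$ at the origin, let $\mathfrak a_s(\eta)=s^{-1}\E[A_0]$. Let $a_s(\varrho)=\int\mathfrak a_s\,d\nu^*_\varrho$. The next lemma is proved in the appendix.

\begin{lem}\label{lem:KV}
\textup{(i)} For fixed $s$, the functions $\mathfrak a_s$ and $a_s$ are bounded and continuous. The difference $\bar A_j(\eta)-s\,\mathfrak a_s(\eta(x_j+\cdot))$ tends to zero uniformly as the distance from $x_j$ to $\{0\}\cup\Lambda^c$ tends to infinity. If $\beta>0$, then $\bar A_B\to0$ uniformly as $n\to\infty$.

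\textup{(ii)} The norms $\|\mathfrak a_s\|_{L^8(\nu^*_\varrho)}$ are bounded uniformly in $s\ge1$ and $\varrho$. Moreover $\mathfrak a_s\to\varrho^2D(\varrho)$ in $L^4(\nu^*_\varrho)$ as $s\to\infty$.
\end{lem}

If $\beta<1$, we apply Lemma \ref{lem:flux} to $h_t$ and discard the term $j=B$ by \eqref{nojump}. If $\beta\ge1$, we apply it to $h_t\one_{\{i\le B\}}$ with $\phi_-$ and to $h_t\one_{\{i>B\}}$ with $\phi_+$. The terms $j=B$ then vanish in the limit, because $\bar A_B\to0$. In both cases \eqref{apr} gives
\[
\mathcal B_n=-\int n\,\E\sum_{j\ne B}\nabla_jh_t\;\phi_{(j)}'(\tfrac jn)\,\frac{\bar A_j}s\,d\tau+o(1).
\]
Only ranks $|j|\le Ln$ contribute, for some constant $L$. We replace $\bar A_j/s$ by $a_s(\rho(\tau,x_j/n))$. By H\"older's inequality, \eqref{apr} and the bound on $\sum r_j^2$, the error is at most
\[
C\Big(\int\frac1n\,\E\sum_{|j|\le Ln}\big|\bar A_j/s-a_s(\rho(\tau,\tfrac{x_j}n))\big|^4\,d\tau\Big)^{1/4}.
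\]
With probability tending to one, these ranks correspond to sites $|x|\le L'n$. By Lemmas \ref{lem:hydro} and \ref{lem:KV}(i), the upper limit in $n$ of the error is at most
\[
C\Big(\int d\tau\int_{-L'}^{L'}du\ \big\|\mathfrak a_s-a_s(\rho(\tau,u))\big\|^4_{L^4(\nu^*_{\rho(\tau,u)})}\Big)^{1/4}.
\]
This tends to zero as $s\to\infty$, by Lemma \ref{lem:KV}(ii) and dominated convergence.

Next let
\[
\psi_s(\tau,y)=a_s\big(\rho(\tau,H_\tau^{-1}(b(\tau)+y))\big)\,\partial_y\phi(\tau,b(\tau)+y).
\]
It is continuous on each closed half-plane. By Lemma \ref{lem:hydro}(ii),
\[
\sup_{j\ne B}\big|a_s(\rho(\tau,\tfrac{x_j}n))\,\phi'_{(j)}(\tfrac jn)-\psi_s(\tau,\tfrac{j-B}n)\big|\longrightarrow0
\]
boundedly and in probability. The last bound in \eqref{apr} allows us to make this substitution, and what remains is $-\int\psi_s\,d\gamma^n$. We use \eqref{grad}, and then the bounded pointwise convergence $a_s(\varrho)\to\varrho^2D(\varrho)$. The result is
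\begin{equation}\label{bulk}
\lim_{s\to\infty}\limsup_{n\to\infty}\Big|\mathcal B_n+\iint a\,\partial_yv\,\partial_y\phi\,dy\,d\tau\Big|=0 .
\end{equation}

\subsection{The barrier term}

If $\beta<1$, then $\mathcal C_n=0$. In general $\mathcal C_n=\mathcal C_n^--\mathcal C_n^+$, where
\[
\mathcal C^-_n=\frac{n^2}s\int\E\sum_{i\le B(\eta_t)}h_t(i)\,\one\{\pi(i)>B(\eta_{t+s})\}\,(\phi_+-\phi_-)\big(\tau,\tfrac{\pi(i)}n\big)\,d\tau
\]
and $\mathcal C_n^+$ is the same expression for crossings from right to left. The number of particles that change side is at most the number $\mathfrak n$ of rings of slow clocks in $(t,t+s]$. This is a Poisson variable of mean $sm\alpha_n$, independent of $\eta_t$. Hence $|\mathcal C_n|\le Cn\alpha_n$ by \eqref{apr}, which settles the case $\beta>1$.

Let $\beta=1$. The event $\{\mathfrak n\ge2\}$ contributes $O(1/n)$. Given $\mathfrak n=1$, the time of the ring is uniform, its bond $\{x,y\}$, $x<0\le y$, has law $p(y-x)/m$, and both are independent of the other clocks. The size of the island of this bond is tight. So, outside an event whose conditional probability tends to zero as $K\to\infty$, a crossing particle satisfies $|i-B|\le K$ and $|\pi(i)-B|\le K$.

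We may then replace $(\phi_+-\phi_-)(\tau,\pi(i)/n)$ by $[\phi]$, because $B/n\to b(\tau)$. We may also replace $h_t(i)$ by $h_t(B)$: by \eqref{osc} the cost is at most $C\int n\,(n^{1/8}\mathcal E)^{1/2}d\tau\to0$.

Before the ring the two sides evolve independently. Let $q^0$ be the transition function of a single particle when the slow bonds are removed. The conditional probability of a crossing from left to right is
\[
\Gamma_s(\eta_t)=\frac1s\int_0^s\sum_{x<0\le y}\frac{p(y-x)}m\,(q^0_{s'}\eta_t)(x)\,\big(1-(q^0_{s'}\eta_t)(y)\big)\,ds' .
\]
We have shown that
\[
\mathcal C_n^-=\alpha m\int[\phi]\;n\,\E\big[h_t(B)\,\Gamma_s(\eta_t)\big]\,d\tau+o(1).
\]
For fixed $s'$ and $x<0$, the mean of $(q^0_{s'}\eta_t)(x)$ tends to $\rho_-$ by Lemma \ref{lem:hydro}(i). Its variance is at most $\sum_zq^0_{s'}(x,z)^2\le C(1+s')^{-1/2}$, by \eqref{neg} and Lemma \ref{lem:rw}. The same holds on the right side, with $\rho_+$. Therefore $\limsup_n\|\Gamma_s(\eta_t)-\lambda_-\|_{L^2(\PP)}\le Cs^{-1/4}$. By \eqref{apr} and \eqref{trace}, and the same argument for $\mathcal C_n^+$,
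\begin{equation}\label{barrier}
\lim_{s\to\infty}\limsup_{n\to\infty}\Big|\mathcal C_n-\theta\int[\phi]\,(\lambda_-v_--\lambda_+v_+)\,d\tau\Big|=0 .
\end{equation}

\subsection{Proof of Theorem \ref{thm} for one particle}

Equations \eqref{start}, \eqref{bulk} and \eqref{barrier} give \eqref{weak}. The equation shows that $\partial_\tau\tilde v$ is square integrable with values in the dual of $\mathcal H^1(\G)$. So $v$ has a version in $C([\tau_*,T];L^2)$. This version equals $v$ at every time, since the continuity of $Y$ makes $\tau\mapsto v_\tau\,dy$ weakly continuous.

Finally take $\Psi=1$. The process $Z$ is continuous, starts at $u_0$, and has no atoms at positive times. If $\beta\ge1$, Proposition \ref{prop:short} shows that $Z_\tau$ is on the side opposite to $u_0$ with probability at most $C\tau^{1/4}$. Thus $v$ is a fundamental solution from $u_0$, and every limit point is the tagged diffusion. \qed

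\section{The $L^2$ estimates}\label{sec:L2}

This section proves Proposition \ref{prop:key}.

\subsection{Regular configurations}

Here ``balanced'' means $\delta/4$-balanced, and blocks are contained in $\Lambda$. Let $k_0$ be a large power of two, depending only on the fixed parameters. Let $k_n$ be the power of two in $[\log^2n,2\log^2n)$. For $x\in\Lambda$, let $K(x)$ be the smallest power of two $k\ge k_0$ such that every $k$-block meeting $[x-3k^3,x+3k^3]$ is balanced.

Let $\mathcal R$ be the set of configurations in which every $k_n$-block is balanced and
\begin{equation}\label{regular}
\sum_{x\in I}e^{2K(x)^{1/4}}\le C_1|I|\qquad\text{for every interval $I\subset\Lambda$ with }|I|\ge n^{1/8}.
\end{equation}
The constant $C_1$ is chosen below. Put $r_j=\exp\{K(x_j)^{1/4}\}$. On $\mathcal R$ we have $K\le k_n$, so $r_j\le n^{o(1)}$.

\begin{proof}[Proof of Proposition \ref{prop:key}(i)]
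A configuration in $\mathcal R$ is $\delta/4$-admissible. In such a configuration an interval $J$ of at least $n^{1/8}$ ranks occupies an interval of at most $C|J|$ sites, so \eqref{regular} gives the bound on $\sum r_j^2$.

Let $t_0\le t\le n^3$. By Lemma \ref{lem:smooth}, $\E\,\eta_t(x)\in[\delta/2,1-\delta/2]$ for all $x$. If $M$ given $k$-blocks are unbalanced, at least half of them deviate in the same direction. By Hoeffding's inequality this has probability at most $2^{M+1}e^{-cMk}$. In particular all $k_n$-blocks are balanced, except with probability $O(n^8e^{-c\log^2n})$.

Fix $I$ as in \eqref{regular} and a power of two $k\in[k_0,k_n]$. At most $2|I|$ blocks of length $k$ lie within distance $3k^3$ of $I$. Let $M=\lceil e^{-4k^{1/4}}|I|\rceil$, so that $M\ge n^{1/10}$. For $k_0$ large, the probability that $M$ of these blocks are unbalanced is at most
\[
\binom{2|I|}M2^{M+1}e^{-cMk}\le2\big(4e\cdot e^{4k^{1/4}-ck}\big)^M\le2^{1-M}.
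\]
We take a union bound over $I$ and $k$. Outside the exceptional event, at most $7k^3e^{-4k^{1/4}}|I|$ sites of $I$ have $K(x)>k$. Then \eqref{regular} holds with
\[
C_1=e^{2k_0^{1/4}}+\sum_k7k^3\,e^{2(2k)^{1/4}-4k^{1/4}}<\infty.\qedhere
\]
\end{proof}

\subsection{The dissipation controls the gradient}

Given $\eta_t$, the clocks after time $t$ are independent of $(\Psi,R_t)$. Hence $h_{t+s}(i)=\E[h_t(\pi^{-1}(i))\,|\,\eta_{t+s}]$. Since $\pi$ is a permutation, orthogonality gives
\begin{equation}\label{diss}
\E\sum_id_i(t,s)=Q(t)-Q(t+s),\qquad\text{where }d_i(t,s)=\big(h_{t+s}(\pi(i))-h_t(i)\big)^2 .
\end{equation}
In particular $Q$ is non-increasing. We first bound one gradient by the dissipation during a unit of time.

\begin{lem}\label{lem:swap}
Let $I\subset\Lambda$ be an interval containing $x_j$ and $x_{j+1}$ at time $t$. Suppose that $I$ lies on one side and has at least $z_0$ holes, or that $j=B$ and the right part of $I$ has at least $z_0+1$ holes. Then
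\[
\omega_j(\nabla_jh_t)^2\le e^{C|I|^3}\,\E\big[d_j(t,1)+d_{j+1}(t,1)\,\big|\,\eta_t\big].
\]
\end{lem}

\begin{proof}
Suppose first that $I$ lies on one side. Nearest-neighbour jumps preserve the order, and they connect any two configurations of $I$ with the same number of particles in at most $|I|^2$ steps. Use them to place the particles $j$ and $j+1$ on adjacent sites followed by $z_0-1$ holes. Let particle $j$ jump by $z_0$, and then restore the configuration by nearest-neighbour jumps. This sequence of jumps transposes the two particles. Call it the first sequence, and let the second sequence be empty.

If $j=B$, begin both sequences with nearest-neighbour jumps that bring particle $j$ to $-1$, empty the site $0$, and move particle $j$ to $0$. Then continue as above in the right part of $I$.

In both cases the two sequences have at most $C|I|^2$ jumps and end in the same configuration. There is a site $y$ to which the first sequence carries particle $j$ and the second carries particle $j+1$. Each sequence has exactly one slow jump if $j=B$, and none otherwise.

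Let $E_1$ and $E_2$ be the events that, during $(t,t+1]$, the clocks of the bonds meeting $I$ ring exactly as prescribed by the respective sequence. Each has probability at least $\omega_je^{-C|I|^3}$. On either event the complement of $I$ evolves by its own clocks, so $\eta_{t+1}$ has the same conditional law on $E_1$ and on $E_2$. Let $\xi$ be the value of $h_{t+1}$ at the rank of the particle at $y$, under this common law. Then
\[
\E\big[d_j(t,1)+d_{j+1}(t,1)\,\big|\,\eta_t\big]\ge\omega_je^{-C|I|^3}\,E\big[(\xi-h_t(j))^2+(\xi-h_t(j+1))^2\big],
\]
and the last expectation is at least $(\nabla_jh_t)^2/2$.
\end{proof}

The factor $e^{C|I|^3}$ is too large to be summed against the probability of long gaps and long clusters. We gain by first letting the process run until such defects have dissolved.

\begin{lem}\label{lem:wait}
Let $\eta_t\in\mathcal R$, $K(x_j)=k$ and $s=L_0k^2$. Then
\[
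\omega_j(\nabla_jh_t)^2\le e^{C\log^3k}\sum_{|i-j|\le k^3+1}\E\big[d_i(t,s)+d_i(t+s,1)\,\big|\,\eta_t\big].
\]
\end{lem}

\begin{proof}
Write $x=x_j(\eta_t)$, and note that $x_{j+1}-x\le2k$. Let $l=\lceil C_2\log k\rceil$. Consider the event $\mathcal G$ on which the following three conditions hold.
\begin{enumerate}
\item During $[t,t+s]$ the particles $j$ and $j+1$ move by at most $k^3/2$, both in position and in rank.
\item At time $t+s$, no $l$ consecutive sites of $\Lambda\cap[x-2k^3,x+2k^3]$ are all empty or all occupied.
\item If $\beta>0$, no slow clock rings during $[t,t+s]$.
\end{enumerate}
We condition on $\eta_t$. Condition (1) fails with probability at most $C/k$, by Lemma \ref{lem:disp}(i). By Lemma \ref{lem:smooth}, the mean occupation at time $t+s$ of the sites in (2) lies in $[\delta/8,1-\delta/8]$. So (2) fails with probability at most $Ck^3(1-\delta/8)^l$, by \eqref{neg}. Condition (3) fails with probability $o(1)$, since $k\le k_n$. For $C_2$ and $k_0$ large we get $\PP(\mathcal G\,|\,\eta_t)\ge1/2$.

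Let $J$ be the set of $i$ such that $i$ and $i+1$ both lie between $\pi(j)$ and $\pi(j+1)$, ends included. Then
\[
|\nabla_jh_t|\le d_j(t,s)^{1/2}+d_{j+1}(t,s)^{1/2}+\sum_{i\in J}|\nabla_ih_{t+s}| .
\]
On $\mathcal G$, every $i\in J$ satisfies $|i-j|\le k^3$. By (1) and (2), it also satisfies the hypothesis of Lemma \ref{lem:swap} at time $t+s$ with $|I|\le Cl$. Moreover $\omega_j(\eta_t)\le C\omega_i(\eta_{t+s})$. This is clear if $\beta=0$. If $\beta>0$, condition (3) shows that $i=B(\eta_{t+s})$ is possible only when $j=B(\eta_t)$.

Square the last display, multiply by $\omega_j\one_{\mathcal G}$, apply Lemma \ref{lem:swap} at time $t+s$, and take the conditional expectation given $\eta_t$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:key}(ii)}

Sum Lemma \ref{lem:wait} over the ranks $j$ with $K(x_j)=k$, and then over $k$ with weights $e^{-k^{1/4}}$. By \eqref{diss},
\[
\mathcal E(t)\le\sum_ke^{C\log^3k-k^{1/4}}\big[Q(t)-Q(t+L_0k^2+1)\big].
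\]
Since $Q$ is non-increasing, integration in time gives
\begin{equation}\label{energy}
\int_t^\infty\mathcal E(t')\,dt'\le C\,Q(t)\qquad\text{for }t\ge t_* .
\end{equation}
It remains to bound $Q$. As $h_t$ is increasing in $\Psi$, we may take $\Psi=1$.

Let $n^{1/8}\le k\le n^2$ and $\eta_t\in\mathcal R$. Divide the ranks on each side into intervals $J$ of lengths between $k$ and $2k$. On each of them, the square of the oscillation of $h_t$ is at most $Ck$ times the part of $\mathfrak e_t$ that comes from $J$. Since $\sum_ih_t(i)=1$, we obtain $\sum_ih_t(i)^2\le2/k+Ck^2\mathfrak e_t$. Hence
\[
Q(t)\le3/k+Ck^2\mathcal E(t)\qquad\text{for }t_0\le t\le n^3 .
\]
Put $\hat Q(s)=Q(t_0+s)$ and let $s\ge n^{1/3}$. Average the last inequality over $[t_0+s,t_0+2s]$ and use \eqref{energy}:
\[
\hat Q(2s)\le3/k+Ck^2\hat Q(s)/s .
\]
With $k=\lfloor c\sqrt s\rfloor$ and $c$ small, this reads $\hat Q(2s)\le Cs^{-1/2}+\hat Q(s)/8$. We iterate from $\hat Q(n^{1/3})\le1$ and get $\hat Q(s)\le Cs^{-1/2}+Cn/s^3$. For $s\ge t_0\ge\sqrt n$ this is at most $Cs^{-1/2}$. \qed

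\section{Several particles}\label{sec:ind}

\begin{proof}[Proof of Theorem \ref{thm}]
We argue by induction on $N$. Each coordinate is tight with continuous limits, so it suffices to show that in any limit point $Z^N$ is independent of $(Z^1,\dots,Z^{N-1})$.

\emph{Step 1: the marked particles become part of the environment.} Call the first $N-1$ particles \emph{marked}, and let $\zeta_t=(\eta_t,X^1_t,\dots,X^{N-1}_t)$. This is a Markov process. Give ranks only to the unmarked particles, which changes $H^n$ by at most $N/n$. Let $R_t$ be the rank of particle $N$, and condition on $\zeta_t$ instead of $\eta_t$ in the definitions of $h_t$ and $\bar A_j$. Sections \ref{sec:tight} to \ref{sec:L2} remain valid, with the following three changes.
\begin{itemize}
\item In Lemma \ref{lem:swap}, marked particles may lie between $x_j$ and $x_{j+1}$. We then exchange $j$ and $j+1$ by at most $2N$ transpositions of neighbouring particles, each made as before; this restores $\zeta$. If $j=B$, both sequences first use such transpositions to make $j$ the last particle on the left. For this we require $z_0+1$ holes in both parts of $I$, which (2) provides in Lemma \ref{lem:wait}. We also take $k_0$ so large that a balanced block contains an unmarked particle.
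\item In the bulk term, $\bar A_j/s$ is close to $\mathfrak a_s$ only when $x_j$ is also far from the marked particles. This excludes a vanishing fraction of the ranks.
\item In the barrier term, a slow jump could be made by a marked particle. At each time $\tau>0$ the marked particles are far from the origin with probability tending to one, because their limits have no atoms. So this possibility is negligible.
\end{itemize}

\emph{Step 2: conditioning on the future of the marked particles.} Let $\Psi'$ be a product of continuous $[0,1]$-valued functions of the rescaled positions of the marked particles at finitely many positive times. Let $\Psi''$ be a product as in Section \ref{sec:char}, involving times up to $\tau_*$. We claim that the limit of $\E[\Psi'\Psi'';R_{\tau n^2}/n\in dy]$ is a solution on $[\tau_*,T]$.

By weak continuity in time, it is enough to prove this on a subinterval whose interior contains none of the times of $\Psi'$. Write $\Psi'\Psi''=\Psi\hat\Psi$, where $\Psi$ collects the factors that precede the subinterval and $\hat\Psi$ those that follow it. Then $\mathfrak m_t=\E[\hat\Psi\,|\,\zeta_t]$ is a martingale with values in $[0,1]$, and
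\[
\E\big[\Psi\hat\Psi\,\one\{R_t=i\}\,\big|\,\zeta_t\big]=\mathfrak m_t\,h_t(i).
\]
The function $\mathfrak m_th_t$ satisfies all the bounds that we used for $h_t$. The integrand in \eqref{start} becomes $\E[\mathfrak m_{t+s}\Sigma]$, where $\Sigma=\sum_ih_t(i)\Sigma_i$ and $\Sigma_i$ is the increment of $\Phi$ for the particle of rank $i$. If we can replace $\mathfrak m_{t+s}$ by $\mathfrak m_t$, then Section \ref{sec:char} applies to $\mathfrak m_th_t$ and proves the claim.

Let $\chi_t^2=\E[(\mathfrak m_{t+s}-\mathfrak m_t)^2\,|\,\zeta_t]$. Orthogonality of martingale increments gives $\int\E\chi_t^2\,d\tau\le s/n^2$. By \eqref{sbp}, up to a term of mean $o(n^{-2})$,
\[
|\Sigma|\le\frac Cn\sum_jg_jA_j+C\,\one_{\{\beta\ge1\}}\|h_t\|_\infty\,\mathfrak n ,
\]
where the $g_j\ge0$ are functions of $\zeta_t$ with $\sum_jg_j\le CV(h_t)$. By uniform integrability,
\[
\E\big[|\mathfrak m_{t+s}-\mathfrak m_t|\,A_j\,\big|\,\zeta_t\big]\le K\chi_t+\epsilon(K),\qquad\text{where }\epsilon(K)\to0\text{ as }K\to\infty .
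\]
Also $\E[|\mathfrak m_{t+s}-\mathfrak m_t|\,\mathfrak n\,|\,\zeta_t]\le C_s\chi_t\sqrt{\alpha_n}$. With \eqref{apr} we obtain
\[
n^2\int\E\big[|\mathfrak m_{t+s}-\mathfrak m_t|\,|\Sigma|\big]\,d\tau\le C_s\big(K/n+\epsilon(K)+n^{-1/2}\big)+o(1).
\]
Letting $n\to\infty$ and then $K\to\infty$ proves the claim.

\emph{Step 3: conclusion.} Tilt the limit law by the limit of $\Psi'$, assumed to have positive mean, and normalize. The tilted law has a bounded density, so $Z^N_\tau\to u_N$ in $\G$ still holds in probability. By the claim, $Z^N$ satisfies Definition \ref{def:Z} under the tilted law. Its law therefore does not depend on $\Psi'$, which is the required independence.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:lln}]
We may take $\eta_0$ deterministic. Let $F_x=F(n^{-1}X^{(x)}_{\cdot\,n^2})$. By Theorem \ref{thm}, $\E F_{x_n}\to E_u[F(Z)]$ along every sequence of occupied sites with $x_n/n\to u$ in $\G$. By (H2) every $u$ is such a limit. So $u\mapsto E_u[F(Z)]$ is continuous on $\G$ and the convergence is locally uniform. In the same way, the case $N=2$ shows that the covariance of $F_x$ and $F_y$ tends to zero uniformly over $x\ne y$ with $|x|,|y|\le Ln$. The result follows from (H1) and Chebyshev's inequality.
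\end{proof}

\appendix
\section{Auxiliary results}\label{sec:aux}

\subsection{The box and the motion of one particle}

\begin{lem}\label{lem:box}
With probability tending to one, the tagged particles have the same trajectories up to time $Tn^2$ in the processes on $\Z$ and on $\Lambda$.
\end{lem}

\begin{proof}
The bonds that ring at the position of a tagged particle have total length of mean $O(n^2)$. So with high probability they all lie in $I=[-n^3,n^3]$. The occupation of a site is found by following the ringing bonds backwards to time $0$, and this backward path is a random walk with rates $c_{x,y}$. The mean number of rings at sites of $I$ is $O(n^5)$. The backward path started just before such a ring leaves $\Lambda$ with probability $O(n^{-6})$. Hence, with high probability, all the occupation variables consulted by the tagged particles agree in the two processes.
\end{proof}

Let $q_t(x,y)$ be the transition function of the walk on $\Lambda$ with rates $c_{x,y}$, so that $\E\,\eta_t=q_t\eta_0$.

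\begin{lem}\label{lem:rw}
For $1\le t\le n^3$, uniformly in $x$ and in the value of $\alpha_n\in[0,\alpha]$,
\[
\sum_yq_t(x,y)^2\le\frac C{t^{1/2}},\qquad
\sum_{y\ne-1}\big(q_t(x,y+1)-q_t(x,y)\big)^2\le\frac C{t^{3/2}},\qquad
\sum_{|y-x|>L\sqrt t}q_t(x,y)\le\frac C{\sqrt L}.
\]
\end{lem}

\begin{proof}
The first bound is Nash's estimate, using the nearest-neighbour bonds on each side. The second holds because the Dirichlet form of $q_t(x,\cdot)$ is at most $Ct^{-1}\|q_{t/2}(x,\cdot)\|_2^2$, by the spectral theorem. For the third, write $q=q_t(x,\cdot)$ and $\psi(y)=y-x$. Then
\[
\frac d{dt}\sum_y\psi(y)^2q(y)^2\le\sum_{y,z}c_{y,z}\,q(y)q(z)\,(\psi(y)-\psi(z))^2\le C\|q\|_2^2 .
\]
So $\sum_y(y-x)^2q(y)^2\le C\sqrt t$, and the Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\begin{lem}\label{lem:smooth}
There is $L_0\ge1$ with the following property. If $L_0k^2\le t\le n^3$ and all $k$-blocks within distance $L_0\sqrt t$ of $x$ are $\delta$-balanced in $\eta$, then $(q_t\eta)(x)\in[\delta/2,1-\delta/2]$.
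\end{lem}

\begin{proof}
Let $q=q_t(x,\cdot)$, and choose $L$ so that $q$ has mass at most $1/4$ beyond distance $L\sqrt t$ from $x$. For a $\delta$-balanced $k$-block $I$,
\[
\sum_Iq\,\eta\ge\delta k\min_Iq\ge\delta\Big(\sum_Iq-k\sum_{y,y+1\in I}|q(y+1)-q(y)|\Big).
\]
Sum over the blocks within distance $L\sqrt t$ of $x$. By Lemma \ref{lem:rw}, the subtracted terms add up to at most $C\sqrt L\,k/\sqrt t$. This is at most $1/4$ when $L_0\ge L$ is large. The same argument applies to $1-\eta$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:hydro}]
(i) We use the main theorem of \cite{CGJ1}. It states that, for $p$ symmetric with $p(1)>0$ and finite variance, and for initial laws satisfying (H1) with entropy $O(n)$ relative to a Bernoulli measure, the empirical density at time $\tau n^2$ converges to the solution of \eqref{heat}.

By Lemma \ref{lem:rw} and symmetry, the kernels $n\,q_{\tau n^2}(\lfloor nu\rfloor,\lfloor nu'\rfloor)$ are bounded and asymptotically equicontinuous on each quadrant, with uniformly small tails. Apply the quoted theorem to product measures of profile $1/2+G$, with $G\in C_c(\R)$ and $|G|\le1/4$. This identifies the limit of the kernels as the heat kernel of \eqref{heat}. Together with (H1), it gives the first claim.

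Let $u\ne0$, and let $\mu$ be a limit point of the laws of $\eta_{\tau n^2}(x_n+\cdot)$. By duality, $\E\prod_{x\in I}\eta_t(x)$ is the expectation of a bounded function of a Markov chain with jump rates at most $C|I|$. Writing that chain as a discrete chain run by a Poisson clock shows that the time derivative is $O(t^{-1/2})$. Hence $\mu$ is invariant for the process without barrier, and so it is a mixture of Bernoulli measures \cite[Section VIII.1]{Lig}. By \eqref{neg} its covariances are non-positive. The mixture is therefore trivial.

(ii) Let $G\in C_c^\infty(\R\setminus\{0\})$ and $\tilde G(u)=\int_u^\infty G$. A jump from $x$ to $y$ changes $\int GH^n$ by $n^{-1}[\tilde G(y/n)-\tilde G(x/n)]$. So $\int GH^n_\tau$ is the sum of a martingale with quadratic variation $O(1/n)$ and a process with drift
\[
n\sum_x\eta_{\tau n^2}(x)\sum_yc_{x,y}\big[\tilde G(\tfrac yn)-\tilde G(\tfrac xn)\big].
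\]
The function $\tilde G$ is constant near $0$ and near $\pm\infty$. Hence the slow bonds and the bonds leaving $\Lambda$ affect the drift by at most $Cn\sum_{z\ge cn}zp(z)=o(1)$. By Taylor's formula and dominated convergence in the jump length, the drift equals $\kappa n^{-1}\sum_x\eta_{\tau n^2}(x)\tilde G''(x/n)+o(1)$, uniformly in the configuration. By (i) and \eqref{neg}, it converges boundedly and in probability to
\[
\kappa\int\rho\,\tilde G''=\kappa\int G\,\partial_u\rho=\partial_\tau\int GH_\tau .
\]
Thus $\int GH^n_\tau\to\int GH_\tau$ uniformly in $\tau$. Since $|H^n_\tau(u)-H^n_\tau(u')|\le|u-u'|+1/n$, the claim follows. The same proof applies to the process on $\Z$.
\end{proof}

\subsection{Displacements of the rank}

\begin{proof}[Proof of Lemma \ref{lem:disp}]
A particle jumps by $z$ at rate at most $Cp(z)$. Its rank then changes by an amount between $0$ and $z$. Other particles jump over it at total rate at most $Cm$, and each such jump changes its rank by $\pm1$. This proves (i). It also shows that
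\begin{equation}\label{decomp}
\Delta_i=M_i+I_i,
\end{equation}
where $M_i$ is the value at time $s$ of a martingale and $I_i$ is the time integral of a bounded drift.

Let $S$ be the random walk with jump rates $C'p(z)$, with $C'$ large. For a smooth convex function $f$, the quantity $f(x+z)-f(x)-zf'(x)$ is non-negative and increases with $|z|$ on each half-line. Apply this to the convex functions $x\mapsto Ef(x+S_{s-s'})$. Evaluated along the martingale at time $s'$, they form a supermartingale. By approximation,
\begin{equation}\label{convex}
\E[f(M_i)\,|\,\eta_t]\le Ef(S_s)\qquad\text{for all convex $f$ of at most quadratic growth.}
\end{equation}
So (ii) holds with $\ve_s(k)=E(|S_s|+Cs-k)_+$, which is summable because $S_s\in L^2$. In particular $\ve_s(k)=o(1/k)$, which gives the tail bound. Finally, by \eqref{defA}, $A_j$ is at most $\sum_{|i-j|\le K}|\Delta_i|$ plus a term of mean at most $2\sum_{k>K}\ve_s(k)$. This gives uniform integrability.
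\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:KV}]
(i) The variable $A_j$ depends only on the particles and clocks in the island of $x_j$. The size of that island is tight and $A_j$ is uniformly integrable, which gives the first two statements. If no slow clock rings then $A_B=0$, which gives the third.

(ii) We work under $\nu^*_\varrho$. The gaps between particles are independent and identically distributed, so the configuration seen from the particle of rank $i$ has law $\nu^*_\varrho$ for every $i$. The environment seen from a particle is a reversible Markov process; let $\mathcal D$ be its Dirichlet form, and let $w$ be the drift of the rank. The increment of the rank changes sign when a transition is reversed, and the sum of the rates times the squared increments is bounded. The Cauchy--Schwarz inequality therefore gives
\[
\Big|\int wf^2\,d\nu^*_\varrho\Big|\le C\,\mathcal D(f)^{1/2}\|f\|_2 .
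\]
By the Feynman--Kac bound \cite[Appendix 1.7]{KL}, $\E\,e^{\lambda I_i}\le e^{C\lambda^2s}$ for all real $\lambda$. So $U_i=\E[I_i^4/s^2\,|\,\eta_0]$ has moments of all orders, bounded uniformly in $s$ and $\varrho$. By \eqref{decomp} and \eqref{convex},
\[
\E\big[(|\Delta_i|-|i|)_+\,\big|\,\eta_0\big]\le E\big(|S_s|-|i|/2\big)_++\frac{C\sqrt s\,(1+U_i)}{(1+|i|/\sqrt s)^3}.
\]
Sum over $i$ and divide by $s$. This bounds $\mathfrak a_s$ in $L^8$. Since $S_s^2/s$ is uniformly integrable, it also shows that the terms with $|i|>L\sqrt s$ contribute an amount that tends to zero in $L^8$ as $L\to\infty$, uniformly in $s\ge1$.

By Lemma \ref{lem:hydro}(ii) for the process on $\Z$ without barrier, $(\Delta_0-\varrho X_s)/\sqrt s\to0$ in probability. So the conditional law of $\Delta_i/\sqrt s$ given $\eta_0$ converges in probability to that of a centred Gaussian variable $\Xi$ of variance $2\varrho^2D(\varrho)$. This is uniform in $i$, because these random laws are identically distributed. The conditional second moments are at most $C(1+U_i)$. Now
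\[
\mathfrak a_s=\frac1{\sqrt s}\sum_{i\le0}\E\Big[\Big(\frac{\Delta_i-|i|}{\sqrt s}\Big)_+\Big|\,\eta_0\Big]+\frac1{\sqrt s}\sum_{i>0}\E\Big[\Big(\frac{-\Delta_i-|i|}{\sqrt s}\Big)_+\Big|\,\eta_0\Big].
\]
The terms with $|i|\le L\sqrt s$ form Riemann sums. Letting $s\to\infty$ and then $L\to\infty$, we find that $\mathfrak a_s$ converges in $L^4$ to
\[
2\int_0^\infty E(\Xi-y)_+\,dy=E\,\Xi_+^2=\varrho^2D(\varrho).\qedhere
\]
\end{proof}

As the bounded limit of the continuous functions $a_s$, the function $\varrho^2D(\varrho)$ is measurable and bounded. For a lower bound, let $\varrho\in[2\delta,1-2\delta]$, and consider the process without barrier started from $\nu^*_\varrho$. The estimates of Subsection \ref{sec:reg} do not involve $D$. They show that the limit law of $R_{n^2}/n$, which is the law of $\Xi$, has a density with $L^2$ norm at most $C(\delta)$. Hence $D(\varrho)\ge c(\delta)>0$.

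\subsection{Uniqueness}

\begin{proof}[Proof of Proposition \ref{prop:uniq}]
If $\beta<1$, let $\mathfrak b_\tau(v,\phi)=\int a\,v'\phi'$ on $\mathcal H^1(\R)$. If $\beta\ge1$, shift $y$ by $b(\tau)$, keeping the same letters, and let
\[
\mathfrak b_\tau(v,\phi)=\int_\G(a\,v'+\dot b\,v)\,\phi'-\theta\,[\phi]\,(\lambda_-v_--\lambda_+v_+)\qquad\text{on }\mathcal H^1(\G);
\]
here $|\dot b|\le\theta$ by \eqref{heat}. In both cases \eqref{weak} says that $\partial_\tau v=-\mathfrak b_\tau(v,\cdot)$. Extend the coefficients to $\tau\in(-1,0]$ by positive constants. The forms are uniformly bounded, and by the trace inequality $\mathfrak b_\tau(v,v)\ge c\|v'\|_2^2-C\|v\|_2^2$.

Fix $\tau_1\le T$ and a smooth function $\psi$ of compact support. By Lions' theorem \cite[Chapter 3]{LM}, the backward problem $\partial_\tau\phi=\mathfrak b_\tau(\cdot,\phi)$, $\phi_{\tau_1}=\psi$, has a solution on $(-1,\tau_1]$ in the energy class. For any solution $v$, the integral $\int v_\tau\phi_\tau$ does not depend on $\tau$. This proves the first assertion.

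Let $\xi=(\phi-\|\psi\|_\infty)_+$. Since $\lambda_\pm\ge0$, we have $\mathfrak b_\tau(\xi,\phi)\ge\mathfrak b_\tau(\xi,\xi)\ge-C\|\xi\|_2^2$. Gronwall's lemma, applied backwards in time, gives $\xi=0$. The same applies to $-\phi$, so $\phi$ is bounded.

If $\beta\ge1$, the even extension of the restriction of $\phi$ to the right half-line solves, on all of $\R$,
\[
\partial_\tau\phi+\partial_y\big(a(\tau,|y|)\,\partial_y\phi-\theta\lambda_+[\phi]\operatorname{sgn}y\big)-\dot b\,\operatorname{sgn}y\;\partial_y\phi=0 .
\]
A similar equation holds for the left half-line. If $\beta<1$, then $\phi$ itself solves $\partial_\tau\phi+\partial_y(a\,\partial_y\phi)=0$. Bounded weak solutions of uniformly parabolic equations in divergence form, with bounded measurable coefficients and data, are locally H\"older continuous \cite[Section III.10]{LSU}. So $\phi$ is continuous on $(-1,\tau_1)\times\G$. For a fundamental solution from $u_0$ we conclude that
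\[
\int v_{\tau_1}\psi=\lim_{\tau\to0}\int v_\tau\phi_\tau=\phi\big(0,H_0(u_0)\big).
\]
The right side does not depend on $v$.
\end{proof}

\end{document}
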